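\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Nev}{\mathcal{N}}
\newcommand{\Npt}{\mathcal{N}_{\mathrm{pt}}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Jack}{\mathcal{J}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\Airy}{\mathrm{Airy}_\beta}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}

\title{Uniqueness for the bulk and edge loop equations\\ at every inverse temperature}
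\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The subject of this paper is the pair of loop equation hierarchies satisfied by the $\Sine$ and $\Airy$ point processes. In \cite{BH}, these hierarchies were shown to characterise the two processes when $\beta$ is rational, and it was conjectured that they do so for every $\beta>0$. We prove this conjecture. In the bulk, we give each half-plane a boundary point at infinity. This turns an arbitrary solution into a harmonic function for a fixed system of differential operators, and we conclude with a Liouville theorem. At the edge, we obtain uniqueness among all random Nevanlinna functions. As an application, the longest rows of a Jack--Plancherel random partition converge to the $\Airy$ process for every value of the Jack parameter.
\end{abstract}

\section{Introduction}

This paper deals with the local limits of one-dimensional log-gases, and with the identities, called loop equations, which these limits inherit from an integration by parts. We ask whether these identities have any other solution.

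Fix $\beta>0$, and set $\theta=\beta/2$ and $\alpha=1/\theta-1$. Let $\Nev$ be the set of Nevanlinna functions, \textit{i.e.} of functions
\[s(w)=b+cw+\int_\R\Big(\frac{1}{x-w}-\frac{x}{1+x^2}\Big)\mu_s(dx),\qquad w\in\C\setminus\R,\]
where $b\in\R$, $c\geq0$, and $\mu_s$ is a positive measure integrating $(1+x^2)^{-1}$. It carries the topology of locally uniform convergence. We write $s\in\Npt$ when $\mu_s$ is a point configuration, \textit{i.e.} a locally finite sum of unit Dirac masses, and we set $s[z,w]=\frac{s(z)-s(w)}{z-w}$, with $s[z,z]=s'(z)$. For a random $s\in\Nev$, the loop equations read
\begin{equation}\label{eq:loop}
\E\Big[\big(s(z)^2+\alpha s'(z)-U(z)\big)\prod_{j=1}^n s(w_j)+\frac1\theta\sum_{j=1}^n\partial_{w_j}s[z,w_j]\prod_{k\neq j}s(w_k)\Big]=0
\end{equation}
for all $n\geq0$ and $z,w_1,\dots,w_n\in\C\setminus\R$. Here $U(z)=-1$ in the bulk, and $U(z)=z$ at the edge.

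In \cite{Joh}, Johansson used the finite-size version of \eqref{eq:loop} to study the global fluctuations of $\beta$-ensembles. The local limits $\Sine$ and $\Airy$ were constructed by Valk\'o and Vir\'ag in \cite{VV}, and by Ram\'irez, Rider and Vir\'ag in \cite{RRV}. In \cite{EHL}, Erbar, Huesmann and Lebl\'e identified $\Sine$ as the only stationary minimiser of a free energy, and in \cite{HZ}, Huang and Zhang characterised the $\Airy$ line ensemble by its time evolution. Both results hold for every $\beta$, but they rely on structures which are absent from \eqref{eq:loop}.

In \cite{BH}, Bourgade and Huang proved that \eqref{eq:loop} alone determines the two processes, provided that $\beta$ is rational. They write $s=-Z'/Z$, and study products in which each half-plane contributes $n$ values of $Z$ and $m$ values of $Z^{-\theta}$. Their expectations solve linear differential equations. Since $Z$ is only defined up to a constant, this requires $n=m\theta$, which is impossible when $\theta$ is irrational. They conjectured that the characterisation is nevertheless true for all $\beta>0$. We prove this, both in the bulk and at the edge.

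In the bulk, our argument has a parallel in a different uniqueness problem. In \cite{Ger}, Gerard asked which random environments represent the Vertex Reinforced Jump Process. He associated to each of them a harmonic function of a Schr\"odinger operator, divided it by a reference solution, and showed from the behaviour at infinity that the ratio is constant on $\mathbb{Z}^d$ for weak reinforcement. He also extended the wired boundary condition of \cite{SZ}, by giving each branch of a tree its own boundary point and sending these points to infinity. Our analogues of the branches are the two half-planes, and their boundary points absorb the excess $\kappa=m\theta-n$. We show that this changes an arbitrary solution by $O(\kappa)$, uniformly in the position of the boundary points, and that the resulting harmonic function does not depend on the solution. It remains to choose $m$ and $n$ so that $\kappa$ is small. Charges at infinity are also familiar in conformal field theory \cite{DoFa}, where two incommensurate shifts were used by Teschner \cite{Tes}.

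At the edge, a Liouville-type theorem can be applied directly to the moments. We show that the moments of two solutions differ by an exponentially small term at infinity, in a sector so wide that this term must vanish, as in Watson's uniqueness theorem \cite{Wat}. This does not require $s\in\Npt$, which allows us to treat the Jack--Plancherel measure for all values of its parameter.

\section{Statement of the results}

\subsection{Previous results}

\begin{defi}
A bulk solution is a law on $\Npt$ which satisfies \eqref{eq:loop} with $U=-1$. An edge solution is a law on $\Nev$ which satisfies \eqref{eq:loop} with $U(z)=z$. In both cases, $s(i)$ is required to have finite moments of all orders.
\end{defi}

The Gaussian $\beta$-ensemble is the law on $\R^N$ whose density is proportional to $\prod_{j<k}|x_j-x_k|^\beta\prod_je^{-\beta Nx_j^2/4}$. The next theorem fixes our normalisations.

\begin{thm}[\cite{VV}, \cite{RRV}]\label{thm:gbe}
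For every $\beta>0$, the point processes $\sum_j\delta_{Nx_j}$ and $\sum_j\delta_{N^{2/3}(x_j-2)}$ converge in law for the vague topology, respectively to $\Sine$ (with intensity $1/\pi$) and to $\Airy$. The latter has infinitely many points, and a largest one.
\end{thm}

\begin{thm}[Theorems 1.5 and 1.11 in \cite{BH}]\label{thm:BH}
Let $\beta$ be rational. Under a bulk solution, $\mu_s$ is the $\Sine$ process. Under an edge solution carried by $\Npt$, it is the $\Airy$ process.
\end{thm}

Conjecture 1.13 in \cite{BH} is the same statement for every $\beta>0$. Our proofs do not use Theorem \ref{thm:BH}.

\subsection{A common form for all bulk solutions}\label{sec:form}

Let $\Pol$ be the algebra of polynomials in the functionals $s\mapsto\int s\,d\nu$, where $\nu$ is a complex measure with compact support in $\C\setminus\R$. It contains the values of $s$ and of its derivatives. For $s\in\Npt$, let $Z$ be a real entire function such that $s=-Z'/Z$. For $\kappa\in\R$ and $y\geq1$, we set
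\[T_y=\Big|\frac{Z(i)}{Z(iy)}\Big|^{2\kappa}=\exp\Big(\kappa\int_i^{iy}s+\kappa\int_{-i}^{-iy}s\Big)=\exp\Big(-2\kappa\int_1^y\Im s(it)\,dt\Big).\]
Given a bulk solution $\P$, let $\P^{\kappa,R}$ be the probability measure proportional to $T_R^{-1}\,\P$. This is our wired boundary condition, with boundary points $iR$ and $-iR$.

\begin{prop}\label{prop:wired}
There is $\kappa_0=\kappa_0(\beta)>0$ such that, for $|\kappa|\leq\kappa_0$, the laws $(\P^{\kappa,R})_{R\geq1}$ are well defined and tight on $\Npt$. If $\P^\kappa$ is any limit point as $R\to\infty$, then for all $\Phi\in\Pol$,
\[\big|\E^\kappa[\Phi]-\E[\Phi]\big|\leq C(\beta,\Phi)\,|\kappa|.\]
\end{prop}

Let now $m,n\geq1$ be integers, and $\kappa=m\theta-n$. We consider $2(m+n)$ variables $w_j$, each with a sign $\tau_j\in\{\pm1\}$ and a charge $q_j$. For each sign, $m$ variables have charge $\theta$, and $n$ variables have charge $-1$. The latter will be allowed to cross the real axis, and we call them mobile. On the convex cone $\Omega=\{w:\tau_j\Im w_j>0\text{ whenever }q_j=\theta\}$, we define
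\[\Xi(w)=\prod_{j:\,q_j=-1}\frac{Z(w_j)}{Z(\tau_ji)}\prod_{j:\,q_j=\theta}\exp\Big(\theta\int_{\tau_ji}^{w_j}s\Big).\]
We will use the following operators of deformed Calogero--Moser type, which appear in \cite{BH} for $\kappa=0$:
\[H_j=\partial_j^2+q_j^2+\frac{q_j}{\theta}\sum_{k\neq j}\frac{q_k\partial_j-q_j\partial_k}{w_j-w_k}.\]

\begin{defi}
\begin{itemize}
\item[(i)] A property holds at infinity if, for each compact $K\subset\Omega$, it holds in a neighbourhood of $rK$ for all large $r$. A function $F$ is harmonic if, at infinity, it is defined, is holomorphic, and satisfies $H_jF=0$ for all $j$ wherever the coordinates are distinct.
\item[(ii)] Let $\sigma$ be a family of signs such that $\sigma_j=\tau_j$ whenever $q_j=\theta$. The chamber $\Omega_\sigma$ is the set of $w$ with distinct coordinates such that $\sigma_j\Im w_j>0$ for all $j$. It is balanced if it has $n$ mobile variables in each half-plane. Its reference function is
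\[\Psi_\sigma(w)=e^{i\sum_jq_j\sigma_jw_j}\,\Pi_\sigma(w),\qquad \Pi_\sigma(w)=\prod_{\sigma_j=1,\ \sigma_k=-1}\Big(\frac{w_j-w_k}{2i}\Big)^{-q_jq_k/\theta},\]
with principal branches.
\end{itemize}
\end{defi}

Every bulk solution gives a harmonic function, whose boundary values are always the same.

\begin{thm}\label{thm:form}
Assume that $|\kappa|\leq\kappa_0$, and let $\P^\kappa$ be as in Proposition \ref{prop:wired}. There is a constant $c>0$ such that $F=c^{-1}\E^\kappa[\Xi]$ is harmonic and, locally uniformly in each chamber,
\[\lim_{r\to\infty}\frac{F(rw)}{\Psi_\sigma(rw)}=\begin{cases}1&\text{if $\Omega_\sigma$ is balanced,}\\0&\text{otherwise.}\end{cases}\]
\end{thm}

These boundary values determine $F$, by the following Liouville theorem.

\begin{thm}\label{thm:liouville}
Let $F$ be harmonic. If $F(rw)/\Psi_\sigma(rw)\to0$ locally uniformly in each chamber, then $F$ is identically zero at infinity.
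\end{thm}

\subsection{Main results}

\subsubsection{Characterisation of $\Sine$ and $\Airy$}

\begin{thm}\label{thm:main}
Let $\beta>0$ be arbitrary.
\begin{itemize}
\item[(i)] There is exactly one bulk solution. Under this law, $\mu_s$ is the $\Sine$ process.
\item[(ii)] There is exactly one edge solution. Under this law, $\mu_s$ is the $\Airy$ process.
\end{itemize}
\end{thm}

No translation invariance is assumed in (i), and $\mu_s$ is not assumed to be atomic in (ii). As in \cite{BH}, uniqueness yields a convergence criterion.

\begin{prop}\label{prop:conv}
Let $(s_N)$ be random elements of $\Npt$ in the bulk case, or of $\Nev$ in the edge case, such that $s_N(i)$ has finite moments of all orders. Assume that for all fixed $n$ and $z,w_1,\dots,w_n$, the left-hand side of \eqref{eq:loop} for $s_N$ is $o(1)\,(1+\E|s_N(i)|^{n+2})$. Then the law of $s_N$ converges to the corresponding solution, and $\mu_{s_N}$ converges in law to $\Sine$ or $\Airy$.
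\end{prop}

\subsubsection{The longest rows of a Jack--Plancherel partition}

The Jack--Plancherel measure on partitions $\lambda=(\lambda_1\geq\lambda_2\geq\dots)$ of $n$ is
\[\Jack_n(\lambda)=\frac{n!\,\theta^n}{\prod_{\square\in\lambda}(a_\square+\theta l_\square+\theta)(a_\square+\theta l_\square+1)},\]
where $a_\square$ and $l_\square$ are the arm and leg lengths of the box $\square$. For $\theta=1$ it is the Plancherel measure, and the limit law of $\lambda_1$ was found by Baik, Deift and Johansson \cite{BDJ}. An extension to all $\theta$ has been expected (see \cite{DF}), and in \cite{GH}, Guionnet and Huang proved it for $\beta\geq1$. We know of no earlier proof for $\beta<1$.

\begin{thm}\label{thm:jack}
For every $\beta=2\theta>0$ and $K\geq1$, under $\Jack_n$, the vector
\[\Big(\frac{\lambda_j-2\sqrt{\theta n}}{\theta^{5/6}n^{1/6}}\Big)_{1\leq j\leq K}\]
converges in law, as $n\to\infty$, to the $K$ largest points of the $\Airy$ process.
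\end{thm}

\subsection{Open questions}

In the bulk, we use the assumption $s\in\Npt$ to continue $Z$ across the real axis. Is it a consequence of \eqref{eq:loop}, as it is at the edge? One can also ask for a rate in Proposition \ref{prop:conv}. In the bulk, a rate obtained by our method would depend on the Diophantine properties of $\beta$, and we do not expect this dependence to be real.

\subsection{Organisation of the paper}

Section \ref{sec:tech} contains the moment bounds used throughout. The Liouville theorem is proved in Section \ref{sec:liouville}. Uniqueness is proved in Section \ref{sec:bulk} for the bulk, and in Section \ref{sec:edge} for the edge. In Section \ref{sec:conv}, we identify the two solutions and prove the convergence results.

\section{Technical prerequisite}\label{sec:tech}

We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable. All constants may depend on $\beta$.

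\subsection{Nevanlinna functions}\label{sec:nev}

For $s\in\Nev$, we have $s[z,w]=c+\int\frac{\mu_s(dx)}{(x-z)(x-w)}$ and $s[z,\bar z]=\Im s(z)/\Im z$. With $y=|\Im z|$, this gives
\begin{equation}\label{eq:nev}
|s'(z)|\leq\frac{|s(z)|}{y},\qquad \big|\partial_ws[z,w]\big|\leq\frac{|s(z)|}{y^2}\ \text{ for }w\in\{z,\bar z\},\qquad |s[z,v]|\leq\frac{2(|s(z)|+|s(v)|)}{y}.
\end{equation}
The last bound follows from the Cauchy--Schwarz inequality if $|\Im v|\geq y/2$, and from $|z-v|\geq y/2$ otherwise. For $s\in\Npt$, the function $y\mapsto|Z(x+iy)|$ is even, and nondecreasing on $[0,\infty)$, since its logarithmic derivative is $\Im s(x+iy)$.

We also recall that $\sup_K|s|\leq C_K|s(i)|$ for compact $K\subset\C\setminus\R$, and that the sets $\{|s(i)|\leq M\}$ are compact in $\Nev$. The map $s\mapsto\mu_s$ is continuous for the vague topology, so $\Npt$ is closed. This has two consequences. First, a sequence of laws for which each moment of $s(i)$ is bounded has a weakly convergent subsequence, along which $\E[\Phi]$ converges for all $\Phi\in\Pol$. Second, if $|s(i)|$ has a finite exponential moment, then the law of $s$ is determined by the joint moments of its Taylor coefficients at $i$ and $-i$.

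\subsection{Loop equations with charges}

Let $D_z$ be the derivation of $\Pol$ such that $D_z\int s\,d\nu=\int\partial_ws[z,w]\,\nu(dw)$. Let $\q$ be a real measure with finite support in $\{|\Im v|\geq1\}$, and with total variation at most $4$. We call $\q$-solution a law on $\Nev$ under which $s(i)$ has all its moments, and
\begin{equation}\label{eq:qloop}
\E\Big[\Big(s(z)^2+\alpha s'(z)-U(z)+\frac1\theta\int s[z,v]\,\q(dv)\Big)\Phi+\frac1\theta D_z\Phi\Big]=0
\end{equation}
for all $z\in\C\setminus\R$ and $\Phi\in\Pol$. By Fubini's theorem, \eqref{eq:loop} is the case $\q=0$. At the edge we only use this case.

\begin{lem}\label{lem:tilt}
Consider a $\q$-solution and a finite sum $\ell=\sum_kc_k\int_{u_k}^{v_k}s$, where $u_k$ and $v_k$ lie in the same half-plane. If $\E[e^{2|\ell|}]<\infty$, then \eqref{eq:qloop} remains true when $\E$ is replaced by $\E[e^\ell\,\cdot\,]$ and $\q$ by $\q+\sum_kc_k(\delta_{v_k}-\delta_{u_k})$.
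\end{lem}

\begin{proof}
We have $D_z\ell=\sum_kc_k(s[z,v_k]-s[z,u_k])$. Apply \eqref{eq:qloop} to $\Phi\ell^p/p!$ and sum over $p\geq0$. The sum is dominated by $e^{|\ell|}$ times an element of $L^2$.
\end{proof}

\subsection{Moment bounds}

Let $s_0(z)=i\sgn\Im z$ in the bulk, and $s_0(z)=\sqrt z$ (principal branch) at the edge. We set $\hat s=s-s_0$. The argument for the next lemma is due to Bourgade, Mody and Pain \cite{BMP}, and is also used in \cite{BH}. We need it to be uniform in the position of the charges.

\begin{lem}\label{lem:mom}
There is $C=C(\beta)$ such that, for any $\q$-solution, any integer $p\geq1$ and any $z$ with $y=|\Im z|>0$,
\[\|\hat s(z)\|_p\leq\frac{C}{|\Im s_0(z)|}\Big(\frac{\sqrt{p\,|U(z)|}}{y}+\frac p{y^2}\Big).\]
In particular, $|s(i)|$ has a finite exponential moment.
\end{lem}

\begin{proof}
Let $Q=s(z)^2-U(z)$, $a=\|Q\|_{2p}$ and $b=\|s(z)\|_{2p}$, so that $b^2\leq|U(z)|+a$. Let $b_*$ be the maximum of $\|s(v)\|_{2p}$ on the support of $\q$, with $b_*=0$ if $\q=0$. We take $\Phi=Q^{p-1}\bar Q^p$, which is a polynomial in $s(z)$ and $s(\bar z)$. By \eqref{eq:nev}, $|D_z\Phi|\leq4p|Q|^{2p-2}|s(z)|^2/y^2$. Then \eqref{eq:qloop} and H\"older's inequality give
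\begin{equation}\label{eq:holder}
a^{2p}\leq Ca^{2p-1}\frac{b+b_*}{y}+Cp\,a^{2p-2}\frac{b^2}{y^2},
\end{equation}
hence $a\leq C(\sqrt p\,b+b_*)/y$. If $\q\neq0$, then $|U|=1$. Choosing for $z$ the point where $b_*$ is attained, we get $b_*^2\leq1+C\sqrt p\,b_*$, so $b_*\leq C\sqrt p$. In all cases, we therefore have $a\leq C\sqrt p\,(|U(z)|^{1/2}+a^{1/2})/y$ for every $z$, which implies $a\leq C(\sqrt{p|U(z)|}/y+p/y^2)$. Finally, $Q=\hat s\,(s+s_0)$ and $|s+s_0|\geq|\Im s_0|$.
\end{proof}

\begin{lem}\label{lem:exp}
There is $c_0=c_0(\beta)>0$ with the following property. Let $\gamma$ be a finite family of segments in $\C\setminus\R$, let $A>0$, and set $L_k=A\int_\gamma|\Im z|^{-k}|dz|$. If $L_2\leq c_0$, then for any $\q$-solution in the bulk,
\[\E\Big[\exp\Big(A\int_\gamma|\hat s(z)||dz|\Big)\Big]\leq C,\]
where $C$ depends only on $\beta$ and on an upper bound for $L_1$.
\end{lem}

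\begin{proof}
By Lemma \ref{lem:mom}, the exponent has $L^p$ norm at most $C(\sqrt pL_1+pL_2)$. The $p$-th term of the exponential series is thus at most $(eC(L_1/\sqrt p+L_2))^p$, and we take $c_0=1/(2eC)$.
\end{proof}

\section{Harmonic functions: Proof of Theorem \ref{thm:liouville}}\label{sec:liouville}

In this section, constants may also depend on $m$ and $n$.

\subsection{Division by the reference function}

\begin{lem}\label{lem:ratio}
Let $F$ be harmonic, and $\varphi=F/\Psi_\sigma$. If $\varphi(rw)$ is bounded as $r\to\infty$, locally uniformly in $\Omega_\sigma$, then it converges locally uniformly to a constant. If this constant is $0$, then $\varphi(rw)=O(r^{-p})$ for every $p$, locally uniformly.
\end{lem}

\begin{proof}
We work on $rK$, where $K\subset\Omega_\sigma$ is compact. Let
\[g_j=\partial_j\log\Psi_\sigma=iq_j\sigma_j-\frac{q_j}\theta\sum_{k:\,\sigma_k\neq\sigma_j}\frac{q_k}{w_j-w_k}.\]
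Then
\[\frac{H_j\Psi_\sigma}{\Psi_\sigma}=g_j^2+q_j^2+\partial_jg_j+\frac{q_j}\theta\sum_{k\neq j}\frac{q_kg_j-q_jg_k}{w_j-w_k}=O(r^{-2}).\]
Indeed, up to $O(r^{-2})$, the last term equals $\frac{2iq_j^2\sigma_j}{\theta}\sum_{\sigma_k\neq\sigma_j}\frac{q_k}{w_j-w_k}$, and $g_j^2+q_j^2$ equals its opposite. Expanding $H_j(\Psi_\sigma\varphi)=0$ and isolating the term $2iq_j\sigma_j\partial_j\varphi$, we get
\[|\partial_j\varphi|\leq C\big(|\partial_j^2\varphi|+r^{-1}|\nabla\varphi|+r^{-2}|\varphi|\big).\]
Suppose that $\varphi(rw)=O(r^{-p})$ locally uniformly, for some $p\geq0$. Cauchy's estimates on discs with radius of order $r$ then show that $(\nabla\varphi)(rw)=O(r^{-p-2})$.

For $p=0$, it follows that $\varphi(rw)$ converges, and that $\varphi(rw)-\varphi(rw')=O(1/r)$, as $\Omega_\sigma$ is connected. If the limit is $0$, integrating along rays from infinity improves $O(r^{-p})$ to $O(r^{-p-1})$, and we conclude by induction.
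\end{proof}

\subsection{A first order system}

As in \cite{BH}, the equations reduce all derivatives to square-free ones. For each family of signs $\eps$, we set $Y_\eps=\prod_j(\partial_j+i\eps_jq_j)F$, and we denote by $|Y|$ the Euclidean norm of $(Y_\eps)_\eps$.

\begin{lem}\label{lem:system}
Let $F$ be a holomorphic solution of the equations $H_jF=0$ near a point $w$ whose coordinates are at mutual distance at least $r\geq1$. Then at $w$,
\[|\partial_jY_\eps-i\eps_jq_jY_\eps|\leq C|Y|/r.\]
Moreover, if $Y(w)=0$, then $F$ vanishes near $w$.
\end{lem}

\begin{proof}
The $Y_\eps$ are obtained from the derivatives $\partial^\nu F$ with all $\nu_j\in\{0,1\}$ by a constant invertible linear map. For any multi-index $\nu$, the equation $H_jF=0$ expresses $\partial^\nu(\partial_j^2+q_j^2)F$ as a combination of derivatives of order at most $|\nu|+1$, with coefficients $O(1/r)$. By induction on the order, $|\partial^\nu F|\leq C_\nu|Y|$ for all $\nu$, which gives the second claim. It also gives $|\partial^\nu(\partial_j^2+q_j^2)F|\leq C_\nu|Y|/r$. The first claim follows, because
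\[(\partial_j-i\eps_jq_j)Y_\eps=\prod_{k\neq j}(\partial_k+i\eps_kq_k)\,(\partial_j^2+q_j^2)F.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Let $w^0\in\Omega$ be a point whose coordinates have distinct integer real parts, with $\Im w^0_j=0$ for the mobile variables and $\Im w_j^0=2\tau_j$ for the others. For $t\in[0,1]$, let $w^{\eps,t}\in\Omega$ be given by $w_j^{\eps,t}=w_j^0-it\eps_j\sgn q_j$. There is $r_0\geq1$ such that Lemma \ref{lem:system} applies at all the points $rw^{\eps,t}$ with $r\geq r_0$. Assume that $Y(r_1w^0)\neq0$ for some $r_1\geq r_0$.

We first move along the ray. For all $\eps$, we have $\Re\sum_ji\eps_jq_jw_j^0\geq-4m\theta$. Therefore $\frac d{dr}\log|Y(rw^0)|\geq-4m\theta-C/r$, and for $r\geq r_1$,
\[|Y(rw^0)|\geq c\,r^{-C}e^{-4m\theta r}.\]

We now fix a large $r$, choose $\eps$ maximising $|Y_\eps(rw^0)|$, and follow the path $u\mapsto rw^{\eps,u/r}$ for $u\in[0,r]$. Along this path,
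\[\frac{dY_{\eps'}}{du}=\Big(\sum_j\eps_j\eps_j'|q_j|\Big)Y_{\eps'}+O(|Y|/r).\]
The rate in brackets is $2n+2m\theta$ for $\eps'=\eps$, and is smaller by at least $2\min(1,\theta)$ otherwise. Hence the inequalities $|Y_{\eps'}|<2|Y_\eps|$ persist along the path when $r$ is large. Indeed, as long as they hold, $\frac d{du}\log|Y_\eps|=2n+2m\theta+O(1/r)$, and at a first time of equality, $|Y_{\eps'}|/|Y_\eps|$ would have a negative derivative. We deduce that
\begin{equation}\label{eq:lower}
|Y(rw^{\eps,1})|\geq c\,r^{-C}e^{(2n-2m\theta)r}.
\end{equation}

Each of the finitely many points $w^{\eps,1}$ lies in a chamber $\Omega_\sigma$. Its mobile coordinates are at distance $1$ from $\R$, and the others are at distance at least $1$. Thus $|\Psi_\sigma|\leq Cr^Ce^{(2n-2m\theta)r}$ on the unit polydisc centred at $rw^{\eps,1}$. By Lemma \ref{lem:ratio} and Cauchy's estimates, $|Y(rw^{\eps,1})|\leq C_pr^{-p}e^{(2n-2m\theta)r}$ for every $p$, which contradicts \eqref{eq:lower}.

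As a result, $Y(rw^0)=0$ for all $r\geq r_0$, and $F$ vanishes near $rw^0$. Any compact subset of $\Omega$ is contained in a convex one which contains $w^0$, so the theorem follows by analytic continuation.
\end{proof}

\section{Uniqueness in the bulk}\label{sec:bulk}

We set $\kappa_0=\min(1,c_0/8)$, and assume that $|\kappa|\leq\kappa_0$. Since $\int_1^\infty t^{-2}dt=1$, Lemma \ref{lem:exp} shows that for any $\q$-solution and any $y\geq1$,
\begin{equation}\label{eq:Tint}
\E\big[e^{4|\log T_y|}\big]<\infty.
\end{equation}
We write $\e_y=\delta_{iy}+\delta_{-iy}$.

\subsection{The wired limit: Proof of Proposition \ref{prop:wired}}

By \eqref{eq:Tint} and Lemma \ref{lem:tilt}, $\P^{\kappa,R}$ is a $\kappa(\e_1-\e_R)$-solution. Lemma \ref{lem:mom} then gives tightness, and shows that $s[z,\pm iR]\to0$ in every $L^p(\P^{\kappa,R})$ for fixed $z$. Hence a limit point $\P^\kappa$ is a $\kappa\e_1$-solution carried by $\Npt$. For later use, let $\tilde\P^{\kappa,R}$ be the probability measure proportional to $T_R\,\P^\kappa$. It is a $\kappa\e_R$-solution.

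\begin{lem}\label{lem:cov}
Let $\Phi\in\Pol$. Under $\P^{\kappa,R}$, as well as under $\tilde\P^{\kappa,R}$, the expectation of
\[\Big(\Im s(iR)-1-\frac{\kappa}{2\theta R}\Big)\Phi\]
is bounded in modulus by $C(\beta,\Phi)R^{-2}$ for all $R\geq1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:mom}, we may assume that $R$ is large. We add the equations \eqref{eq:qloop} at $z=iR$ and $z=-iR$. Below, $\sum_z$ is the sum over these two points, and the error terms hold in every $L^p$. We have $\hat s(z)=O(1/R)$ by Lemma \ref{lem:mom}, hence $s'(z)=O(R^{-2})$ by Cauchy's formula, and $s(z)/z=1/R+O(R^{-2})$. This gives
\begin{align*}
\sum_z\big(s(z)^2+\alpha s'(z)+1\big)&=-4\big(\Im s(iR)-1\big)+O(R^{-2}),\\
\sum_z\int s[z,v]\,\e_1(dv)&=\sum_z\frac{2s(z)-s(i)-s(-i)}{z}+O(R^{-2})=\frac4R+O(R^{-2}),\\
\sum_z\int s[z,v]\,\e_R(dv)&=\sum_z\Big(s'(z)+\frac{\Im s(iR)}R\Big)=\frac2R+O(R^{-2}).
\end{align*}
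For both measures, the charges therefore contribute $2\kappa/(\theta R)+O(R^{-2})$. Finally, for $w$ in a compact set, $\partial_ws[z,w]=-s'(w)/z+O(R^{-2})$. The main term is odd in $z$, so $\sum_zD_z\Phi=O(R^{-2})$.
\end{proof}

Thanks to \eqref{eq:Tint}, we can differentiate in $R$:
\[\frac{d}{dR}\E^{\kappa,R}[\Phi]=2\kappa\Big(\E^{\kappa,R}[\Phi\Im s(iR)]-\E^{\kappa,R}[\Phi]\,\E^{\kappa,R}[\Im s(iR)]\Big).\]
By Lemma \ref{lem:cov}, applied to $\Phi$ and to $1$, this is at most $C(\beta,\Phi)|\kappa|R^{-2}$ in modulus. As $\P^{\kappa,1}=\P$, an integration over $[1,\infty)$ proves Proposition \ref{prop:wired}.\qed

\subsection{Boundary values: Proof of Theorem \ref{thm:form}}

Let $\kappa=m\theta-n$. By Lemma \ref{lem:cov},
\[\frac d{dr}\log\E^\kappa[T_r]=-2\kappa\,\tilde\E^{\kappa,r}[\Im s(ir)]=-2\kappa-\frac{\kappa^2}{\theta r}+O(r^{-2}).\]
Hence $r^{\kappa^2/\theta}e^{2\kappa r}\E^\kappa[T_r]$ has a limit $c\in(0,\infty)$, and we set $F=c^{-1}\E^\kappa[\Xi]$.

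Fix a chamber $\Omega_\sigma$. At the point $(\tau_jir)_j$, we have $\Xi=T_r$. At the point $(\sigma_jir)_j$, we thus have $\Xi=\chi T_r$, where $\chi$ is an integer power of $Z(ir)/Z(-ir)$. In particular $|\chi|=1$, and $\chi=1$ if $\Omega_\sigma$ is balanced. Since $\sum_jq_j=2\kappa$, we get, whenever $\sigma_j\Im w_j>0$ for all $j$,
\begin{equation}\label{eq:Xi}
\Xi(rw)=\chi\,T_r\,e^{2\kappa r+ir\sum_jq_j\sigma_jw_j}\,e^{V_r(w)},\qquad V_r(w)=\sum_jq_j\int_{\sigma_jir}^{rw_j}\hat s.
\end{equation}
When $w$ stays in a compact set of such points, the segments in $V_r(w)$ satisfy $L_1=O(1)$ and $L_2=O(1/r)$ in Lemma \ref{lem:exp}. So for large $r$, the expectation of $e^{4|V_r(w)|}$ is bounded uniformly in $r$ and $w$, under $\P^\kappa$ and under $\tilde\P^{\kappa,r}$.

Let us check that $F$ is harmonic. Let $K\subset\Omega$ be compact. We may assume that it is convex, and that its interior contains a closed ball $K'\subset\Omega_\tau$. Raising the mobile variables to a large enough fixed height does not decrease $|\Xi(rw)|$, by Section \ref{sec:nev}. With \eqref{eq:Xi}, this shows that $\E^\kappa|\Xi|$ is bounded on $rK$ for each large $r$, so $F$ is holomorphic in its interior.

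On $rK'$, we have $\Xi(w)=e^\ell$ with $\ell=\sum_jq_j\int_{\tau_ji}^{w_j}s$, and $\E^\kappa[e^{2|\ell|}]<\infty$ by \eqref{eq:Tint}, the bound on $V_r$ and the Cauchy--Schwarz inequality. In Lemma \ref{lem:tilt}, the charges at $\pm i$ cancel, and only $\sum_jq_j\delta_{w_j}$ remains. Taking $\Phi=1$ and $z=w_j$, we obtain
\[\E^\kappa\Big[\Big(s(w_j)^2+1+\Big(\alpha+\frac{q_j}\theta\Big)s'(w_j)+\frac1\theta\sum_{k\neq j}q_ks[w_j,w_k]\Big)\Xi\Big]=0.\]
For both values of the charge, $\alpha+q_j/\theta=1/q_j$. Since $\partial_j\Xi=q_js(w_j)\Xi$, multiplying by $q_j^2$ gives $H_jF=0$ on $rK'$. This extends to the interior of $rK$ by analytic continuation.

Suppose now that $\Omega_\sigma$ has $n+l$ mobile variables in the upper half-plane. The two half-planes then carry total charges $\kappa-l$ and $\kappa+l$, so $\Pi_\sigma$ is homogeneous of degree $(l^2-\kappa^2)/\theta$. By \eqref{eq:Xi} and the definition of $c$,
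\[\frac{F(rw)}{\Psi_\sigma(rw)}=(1+o(1))\,\frac{r^{-l^2/\theta}}{\Pi_\sigma(w)}\,\tilde\E^{\kappa,r}\big[\chi e^{V_r(w)}\big].\]
If $l\neq0$, this tends to $0$ locally uniformly. If $l=0$, it is locally bounded, so it tends to a constant by Lemma \ref{lem:ratio}. To find this constant, take $w$ within a small distance $\eta$ of $(\sigma_ji)_j$. Then $\Pi_\sigma(w)=1+O(\eta)$, and $\|V_r(w)\|_2=O(\eta)$ uniformly in $r$, by Lemma \ref{lem:mom}. As $|e^V-1|\leq|V|e^{|V|}$, the constant is $1+O(\eta)$, hence it equals $1$.\qed

\subsection{Recovering the moments: Proof of uniqueness in Theorem \ref{thm:main} (i)}

Let $\P_1$ and $\P_2$ be bulk solutions, and let $m,n\geq1$ be such that $\kappa=m\theta-n$ satisfies $|\kappa|\leq\kappa_0$. By Theorems \ref{thm:form} and \ref{thm:liouville}, we have $c_1^{-1}\E_1^\kappa[\Xi]=c_2^{-1}\E_2^\kappa[\Xi]$ near the point $(\tau_jiy)_j$, for all large $y$. We differentiate $k_j\geq0$ times in each mobile variable at this point, and get
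\begin{equation}\label{eq:TM}
c_1^{-1}\E_1^\kappa[T_yM_y]=c_2^{-1}\E_2^\kappa[T_yM_y],\qquad M_y=\prod_{j:\,q_j=-1}\frac{Z^{(k_j)}(\tau_jiy)}{Z(\tau_jiy)}.
\end{equation}
Each $Z^{(k)}/Z$ is a polynomial in $s$ and its derivatives, so $M_y\in\Pol$. The second expression of $T_y$ in Section \ref{sec:form} is holomorphic in $y$, and by Lemma \ref{lem:exp} it is locally bounded in $L^2$ on a complex neighbourhood of $[1,\infty)$. Both sides of \eqref{eq:TM} are therefore analytic there, and \eqref{eq:TM} holds at $y=1$, where $T_1=1$. The choice $k_j=0$ for all $j$ gives $c_1=c_2$.

We have shown that $\E_1^\kappa[M]=\E_2^\kappa[M]$ for every monomial $M$ of degree at most $n$ in the variables $Z^{(k)}(\pm i)/Z(\pm i)$. By Proposition \ref{prop:wired},
\[\big|\E_1[M]-\E_2[M]\big|\leq 2C(\beta,M)\,|m\theta-n|.\]
Dirichlet's approximation theorem provides integers $m,n\to\infty$ such that $m\theta-n\to0$. Thus $\E_1[M]=\E_2[M]$ for every monomial $M$. The Taylor coefficients of $s=-Z'/Z$ at $\pm i$ are polynomials in the same variables, so they have the same joint moments under $\P_1$ and $\P_2$. By Lemma \ref{lem:mom} and Section \ref{sec:nev}, $\P_1=\P_2$.\qed

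\section{Uniqueness at the edge}\label{sec:edge}

Let $\P_1$ and $\P_2$ be edge solutions. We fix $n_0\geq1$, and points $v_1,\dots,v_{n_0}$, each within distance $1/20$ of $i$ or $-i$. The function
\[f(\zeta)=\E_1\Big[\prod_{j=1}^{n_0}\hat s(\zeta v_j)\Big]-\E_2\Big[\prod_{j=1}^{n_0}\hat s(\zeta v_j)\Big]\]
is holomorphic in a neighbourhood of the sector $S=\{\zeta\neq0:|\arg\zeta|\leq5\pi/12\}$.

\subsection{Exponential decay at infinity}

Loop equations are usually iterated a fixed number of times, in order to get asymptotic expansions (see \cite{BG}). Here the number of iterations will be of order $|\zeta|^{3/2}$. To keep the cost of one step bounded, we place the variables on distinct circles.

\begin{prop}\label{prop:decay}
There is $c>0$ such that $|f(\zeta)|\leq e^{-c|\zeta|^{3/2}}$ for all $\zeta\in S$ of large enough modulus.
\end{prop}

\begin{proof}
Write $\zeta=re^{i\vartheta}$ and $L=r^{3/2}$. For $0<t\leq1/5$, let $B_t$ be the union of the closed discs of radius $t$ centred at $\pm ie^{i\vartheta}$. Since $\cos(5\pi/12)>1/4$, these sets lie in a fixed compact subset of $\C\setminus\R$. We set $X(w)=r^{-1/2}\hat s(rw)$ and
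\[\Delta_n(w_1,\dots,w_n)=\E_1\Big[\prod_{j=1}^nX(w_j)\Big]-\E_2\Big[\prod_{j=1}^nX(w_j)\Big],\]
with $\Delta_0=\Delta_{-1}=0$. By Lemma \ref{lem:mom}, $\|X(w)\|_p\leq C(\sqrt p/L+p/L^2)$ on $B_{1/5}$. Hence
\begin{equation}\label{eq:apriori}
|\Delta_n|\leq(C/\sqrt L)^n\quad\text{on }B_{1/5}^n,\text{ for }1\leq n\leq L.
\end{equation}

Let $w=(w_2,\dots,w_n)$, and let $w^j$ be $w$ with $w_j$ removed. We apply \eqref{eq:qloop} at the point $rz$ to $\Phi=\prod_{j=2}^nX(w_j)$, divide by $r$, and subtract the equations for the two solutions. This gives
\begin{align}\label{eq:rec}
-2\sqrt z\,\Delta_n(z,w)={}&\Delta_{n+1}(z,z,w)+\frac\alpha L\Big(\partial_z\Delta_n(z,w)+\frac{\Delta_{n-1}(w)}{2\sqrt z}\Big)\\
&+\frac1{\theta L^2}\sum_{j=2}^n\Big(\frac{\Delta_{n-1}(z,w^j)-\Delta_{n-1}(w)}{(z-w_j)^2}-\frac{\partial_{w_j}\Delta_{n-1}(w)}{z-w_j}\Big)\nonumber\\
&+\frac1{\theta L^2}\sum_{j=2}^n\partial_{w_j}s_0[z,w_j]\,\Delta_{n-2}(w^j).\nonumber
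\end{align}

Let $A\geq1$ be a constant to be chosen, and $h=A/L$. For $(n-1)h<t\leq1/5$, we denote by $N_n(t)$ the maximum of $|\Delta_n|$ on $B_t\times B_{t-h}\times\dots\times B_{t-(n-1)h}$. By the maximum principle, it is attained at a point $(z,w)$ where each variable lies on the boundary of its set. At such a point $|z-w_j|\geq(j-1)h$, so that
\[\sum_{j=2}^n|z-w_j|^{-2}\leq2h^{-2}.\]
Assume that $t+h\leq1/5$. Each undifferentiated term $\Delta_k$ on the right-hand side of \eqref{eq:rec} is then bounded by $N_k(t+h)$, and $|\partial_z\Delta_n(z,w)|\leq N_n(t+h)/h$. Moreover,
\[\sum_{j=2}^n|\partial_{w_j}\Delta_{n-1}(w)|\leq N_{n-1}(t+h)/h.\]
This is Cauchy's estimate for $u\mapsto\Delta_{n-1}(w+u\omega)$ on $\{|u|\leq h\}$, where $|\omega_j|=1$ and $\omega_j\partial_{w_j}\Delta_{n-1}(w)\geq0$. Altogether, for a constant $C_1\geq1$ depending only on $\beta$,
\[N_n(t)\leq C_1\Big(N_{n+1}+\frac{N_n}{A}+\Big(\frac1L+\frac1{A^2}\Big)N_{n-1}+\frac n{L^2}N_{n-2}\Big)(t+h).\]
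We take $A=10C_1$. If $L\geq A^3$ and $n\leq L$, it follows that
\[A^nN_n(t)\leq\frac12\max_{1\leq k\leq n+1}A^kN_k(t+h).\]

We iterate this $M=\lfloor L/(10A)\rfloor$ times, starting from $n=n_0$ and $t=1/10$. After $l$ steps, we have $t=1/10+lh\leq1/5$ and $k\leq n_0+l$. For large $L$, all the indices are therefore at most $L$, and all the radii are at least $1/10-(n_0-1)h\geq1/20$. At the last step, $A^kN_k\leq1$ by \eqref{eq:apriori}. Thus $|\Delta_{n_0}|\leq2^{-M}$ on $B_{1/20}^{n_0}$. We conclude by noting that $f(\zeta)=r^{n_0/2}\Delta_{n_0}(e^{i\vartheta}v_1,\dots,e^{i\vartheta}v_{n_0})$.
\end{proof}

\subsection{Vanishing of the difference: Proof of uniqueness in Theorem \ref{thm:main} (ii)}

The function $g(\xi)=f((1+\xi)^{5/6})$ is holomorphic near the half-plane $\{\Re\xi\geq0\}$. By Proposition \ref{prop:decay}, it satisfies $|g(\xi)|\leq Ce^{-c|\xi|^{5/4}}$ there. So $g$ is bounded, and
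\[\int_\R\frac{\log|g(it)|}{1+t^2}\,dt=-\infty.\]
This is impossible for a nonzero bounded holomorphic function on a half-plane. Hence $f(1)=g(0)=0$. Since $n_0$ and the points $v_j$ are arbitrary, the Taylor coefficients of $s$ at $\pm i$ have the same joint moments under $\P_1$ and $\P_2$. As before, $\P_1=\P_2$.\qed

\section{Convergence to the solutions}\label{sec:conv}

\subsection{Existence and identification: Proofs of Proposition \ref{prop:conv} and Theorem \ref{thm:main}}

Let $(s_N)$ be as in Proposition \ref{prop:conv}. We repeat the proof of Lemma \ref{lem:mom} with $z=i$ and $\q=0$. As $\Phi$ has degree $4p-2$, inequality \eqref{eq:holder} holds with an additional term $o(1)(1+\E|s_N(i)|^{4p})=o(1)(1+a^{2p})$. Since $b^2\leq1+a$, this shows that $a$ is bounded in $N$. By Section \ref{sec:nev}, the sequence is tight, and its limit points are solutions. By Sections \ref{sec:bulk} and \ref{sec:edge} there is at most one solution, so the sequence converges.

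It remains to exhibit one such sequence in each case, and to identify its limit. For the Gaussian $\beta$-ensemble, let $G(z)=\sum_j(x_j-z)^{-1}$. An integration by parts along the vector field $((x_j-z)^{-1})_j$ gives
\[\E\Big[\big(G(z)^2+\alpha G'(z)+NzG(z)+N^2\big)\Phi(G)+\frac1\theta D_z\Phi(G)\Big]=0.\]
It follows that $s_N(z)=N^{-1}G(z/N)$ satisfies the bulk equations with the term $N^{-1}zs_N(z)$ added to the first factor. Likewise, $s_N(z)=N^{-2/3}(G(2+N^{-2/3}z)+N)$ satisfies the edge equations with the added term $N^{-1/3}zs_N(z)$. Both sequences satisfy the assumptions of Proposition \ref{prop:conv}, so both solutions exist. Theorem \ref{thm:gbe} and the continuity of $s\mapsto\mu_s$ identify the law of $\mu_s$. This completes both proofs.\qed

\subsection{The Jack--Plancherel measure: Proof of Theorem \ref{thm:jack}}

The content of the box in row $j$ and column $k$ is $c_\square=(k-1)-\theta(j-1)$. For a partition $\lambda$ with at most $J$ rows, let
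\begin{equation}\label{eq:W}
W_\lambda(x)=x\prod_{\square\in\lambda}\frac{(x-c_\square-1)(x-c_\square+\theta)}{(x-c_\square)(x-c_\square-1+\theta)}=(x+\theta J)\prod_{j=1}^J\frac{x-\lambda_j+\theta(j-1)}{x-\lambda_j+\theta j}.
\end{equation}

\begin{thm}[\cite{Ker}]\label{thm:kerov}
There are positive numbers $p_\square(\lambda)$ and $r_\square(\lambda)$ such that
\[\frac1{W_\lambda(x)}=\sum_{\square\text{ addable}}\frac{p_\square(\lambda)}{x-c_\square},\qquad W_\lambda(x)=x-\sum_{\square\text{ removable}}\frac{r_\square(\lambda)}{x-c_\square-1+\theta}.\]
The Markov chain which starts from the empty partition, and adds $\square$ with probability $p_\square$, has law $\Jack_n$ at time $n$. Moreover, $\theta(n+1)\Jack_n(\lambda)p_\square(\lambda)=\Jack_{n+1}(\lambda+\square)r_\square(\lambda+\square)$.
\end{thm}

We first let $n$ be a Poisson variable with mean $t\to\infty$. We set $\Lambda=\sqrt{\theta t}$ and $h=(\theta/\Lambda)^{1/3}$, and make the change of variable $x=\Lambda(2+h^2z)=2\Lambda+\theta z/h$. Let
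\[u(z)=\frac{W_\lambda(x)}\Lambda,\qquad s(z)=\frac{u(z)-1}h=\frac1h+hz+\sum_\square\frac{\rho_\square}{\xi_\square-z}.\]
Here and below, sums run over the removable boxes, the $\xi_\square$ are the rescaled poles of $W_\lambda$, and $\rho_\square=r_\square/(\Lambda^2h^3)$. Note that $s\in\Nev$, but in general $s\notin\Npt$. We also set
\[Q(z)=\frac{s(z)^2}{u(z)}-z=\frac{u(z)+u(z)^{-1}-2}{h^2}-z=\frac1{h^2u(z)}+\frac1h\sum_\square\frac{\rho_\square}{\xi_\square-z}.\]

Let $\Phi$ be a function of $\lambda$ which grows at most polynomially with its size, and $\nabla_\square\Phi=\Phi(\lambda-\square)-\Phi(\lambda)$. Theorem \ref{thm:kerov} gives $\E[\Lambda^2\Phi/W_\lambda(x)]=\E[\sum_\square r_\square\Phi(\lambda-\square)/(x-c_\square)]$. With $z'=z+\alpha h$, this becomes
\begin{equation}\label{eq:disc}
\E\Big[\Big(Q(z)+\alpha\sum_\square\frac{\rho_\square}{(\xi_\square-z)(\xi_\square-z')}\Big)\Phi+\frac1h\sum_\square\frac{\rho_\square\nabla_\square\Phi}{\xi_\square-z'}\Big]=0,
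\end{equation}
which is a discrete loop equation of the type introduced by Nekrasov (see \cite{Nek}, \cite{BGG}). Finally, the first product in \eqref{eq:W} gives
\begin{equation}\label{eq:grad}
\frac{\nabla_\square u(w)}{u(w)}=\frac{h^2}{\theta(w-\xi_\square-h)(w-\xi_\square+h/\theta)}.
\end{equation}

\begin{lem}\label{lem:jack}
Let $z=E+i$ with $0\leq E\leq h^{-2}$. For each $p$, we have $\|Q(z)\|_p\leq C_p$ for small $h$, uniformly in $E$. Moreover, if $\arg u(z)\geq h/5$, then $1+|Q(z)|\geq c|z|^{1/2}$.
\end{lem}

\begin{proof}
We omit the argument $z$, and set $I=\Im s$ and $B=|z|^{1/2}+|Q|^{1/2}+h|Q|$. From $u+u^{-1}=2+h^2(Q+z)$ and $h^2|z|\leq2$, we get
\begin{equation}\label{eq:u}
|u|+|u|^{-1}\leq C(1+h^2|Q|),\qquad|u-u^{-1}|\leq ChB.
\end{equation}
Since $hI\leq\Im(u-u^{-1})$, we have $I\leq CB$. By \eqref{eq:grad} and \eqref{eq:u}, we also have $|\nabla_\square Q|\leq ChB|z-\xi_\square|^{-2}\leq C(1+|Q|)$. We claim that
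\begin{equation}\label{eq:IB}
I^2+IB\leq C(1+|Q|+h^2|Q|^2).
\end{equation}

If $|z|\leq2(1+|Q|)$, this follows from $I\leq CB$, and the last assertion of the lemma is clear. Otherwise, $|Q|<|z|/2\leq E$, so that $|u|+|u|^{-1}\leq C$ and $B\leq C|z|^{1/2}$. The polynomial $X^2-hEX-E$ has two real roots at distance at least $2\sqrt E$ from each other, and its value at $s$ is $(Q+i)u$. Therefore $I\sqrt E\leq C(1+|Q|)$, which gives \eqref{eq:IB}. In this case we also have $\Re(u+u^{-1})>0$, hence $\Re u>0$. So $\arg u\leq\frac\pi2hI/|u|\leq Ch(1+|Q|)|z|^{-1/2}$, which gives the last assertion.

We now take $\Phi=Q^{p-1}\bar Q^p$ in \eqref{eq:disc}. It has polynomial growth, because $|W_\lambda(x)|\geq\Im x$ and $\sum_\square r_\square=\theta|\lambda|$. Using $\sum_\square\rho_\square|z-\xi_\square|^{-2}\leq I$, and then \eqref{eq:IB}, we obtain
\[\E|Q|^{2p}\leq C_p\E\big[I|Q|^{2p-1}+IB(1+|Q|)^{2p-2}\big]\leq C_p\E\big[(1+|Q|)^{2p-1/2}+h(1+|Q|)^{2p}\big].\]
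For small $h$, this bounds $\E|Q|^{2p}$.
\end{proof}

By Lemma \ref{lem:jack} at $z=i$, \eqref{eq:u}, and the identity $s^2=(Q+z)u$, each moment of $s(i)$ and of $1/u(i)$ is bounded as $h\to0$. Both $s$ and $-1/u$ belong to $\Nev$, so these bounds extend to compact subsets of $\C\setminus\R$. For fixed $z$ and $w$, with errors in every $L^p$ and uniform in $\square$, we then have
\[Q(z)=s(z)^2-z+O(h),\qquad\frac{\nabla_\square s(w)}h=\frac{1+O(h)}{\theta(\xi_\square-w)^2},\]
and the first sum in \eqref{eq:disc} equals $s'(z)+O(h)$. Recall that $\partial_ws[z,w]=\sum_\square\rho_\square(\xi_\square-z)^{-1}(\xi_\square-w)^{-2}$, and that $\sum_\square\rho_\square/(1+\xi_\square^2)\leq|s(i)|$. Taking $\Phi=\prod_js(w_j)$ in \eqref{eq:disc}, we see that $s$ satisfies the edge equations \eqref{eq:loop} up to $O(h)$. By Proposition \ref{prop:conv}, its law converges to the edge solution. The same holds for $h^{-1}\log u=h^{-1}\log(1+hs)$.

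By the second product in \eqref{eq:W}, $h^{-1}\log u$ is a Nevanlinna function whose measure has density $h^{-1}\sum_{j\geq1}\mathbf 1_{[\eta_j,\eta_j+h]}$, where
\[\eta_j=\frac h\theta(\lambda_j-\theta j-2\Lambda)=\frac{\lambda_j-2\sqrt{\theta t}}{\theta^{5/6}t^{1/6}}-hj.\]
Therefore $\sum_j\delta_{\eta_j}$ converges in law to $\Airy$ for the vague topology.

Let us show that no point escapes to $+\infty$. If $\eta_1\in[E,E+1]$ with $0\leq E\leq h^{-2}$, then $\arg u(E+i)\geq h/5$. By Lemma \ref{lem:jack} with $p=4$, this has probability at most $C(1+E)^{-2}$. If $\eta_1>h^{-2}$, then $\lambda_1>3\Lambda$. Deleting the first row does not change the arms and legs of the other boxes, so
\[\P[\lambda_1=k]\leq\frac{\Lambda^{2k}}{\prod_{a=0}^{k-1}(a+\theta)(a+1)}\leq\frac k\theta\Big(\frac{e\Lambda}{k}\Big)^{2k},\]
and $\P[\lambda_1>3\Lambda]\to0$. Hence $\limsup_{t\to\infty}\P[\eta_1>E]\leq C/E$ for $E\geq1$. Together with the vague convergence, this shows that $(\eta_1,\dots,\eta_K)$ converges in law to the $K$ largest points of $\Airy$.

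Finally, we run the chain of Theorem \ref{thm:kerov} in continuous time with rate $1$. With probability tending to $1$, its state after $n$ jumps lies, for inclusion, between its states at the times $t_\pm=n\pm n^{3/5}$. Since $\sqrt{t_\pm}-\sqrt n=o(n^{1/6})$, the rescaled rows of these two states have the same limit law, and Theorem \ref{thm:jack} follows.\qed

\end{document}
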